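\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{xcolor}
\usepackage[colorlinks,linkcolor=blue!70!black]{hyperref}
\usepackage[a4paper,margin=1.8cm]{geometry}
\usepackage{tikz-cd}

\newcommand{\ra}{\rightarrow}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\expE}{{\mathbb E}}
\newcommand{\Ind}{{\mathbf 1}}
\newcommand{\Law}{{\mathcal L}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\ua}{\underline a}
\newcommand{\oa}{\overline a}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newtheorem{cond}[theo]{Condition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{prob}[theo]{Problem}

\begin{document}

\title{Selection Principle for the Diffusive\\ Lifshitz-Slyozov-Wagner Equation}
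\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lifshitz-Slyozov-Wagner (LSW) equation of Ostwald ripening has a one-parameter family of self-similar solutions. Which of them is approached, if any, depends on fine details of the initial data. It has long been expected that adding any amount of diffusion selects the smooth profile predicted by Lifshitz and Slyozov. This is known for a simplified model with linear drift. We prove it for the LSW drift itself, for all initial data of bounded support, and we obtain the coarsening law $L(t)\sim 4t/27$. We view the equation as a killed McKean-Vlasov diffusion and show that its rescaled conditional laws accumulate on solutions of the equation without diffusion. A maximum principle shows that these solutions have locally exponential tails. We then prove a rigidity theorem which identifies them with the smooth profile.
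\end{abstract}

\tableofcontents

\section{Introduction}

The late stage of phase separation, in which large droplets grow at the expense of small ones, has been described since 1961 by the mean field theory of Lifshitz and Slyozov \cite{LS} and Wagner \cite{Wagner}. The theory predicts a universal distribution of droplet sizes. In this paper we prove that prediction when the sizes are subject to an arbitrarily small amount of noise.

Let $c(x,t)$ be the density of droplets of volume $x>0$. The LSW equation is:
\begin{equation}\label{eq:LSW}
\partial_tc+\partial_x\Big[\Big(\big(\tfrac{x}{L(t)}\big)^{1/3}-1\Big)c\Big]=0,\qquad L(t)^{1/3}=\frac{\int x^{1/3}c\,dx}{\int c\,dx}.
\end{equation}
Droplets disappear on reaching $0$, and the choice of $L$ keeps the total volume $\int xc\,dx$ constant. For every $0<\beta\leq 4/27$ there is a self-similar solution with $L(t)=\beta t$. Only the one with $\beta=4/27$ is smooth at the upper end of its support, and Lifshitz and Slyozov argued that it describes the long-time behaviour. For \eqref{eq:LSW} this is false in general. Niethammer and Pego \cite{NP} showed that the behaviour is governed by the initial data near the largest droplet, and that for a dense set of data no self-similar solution is approached.

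Equation \eqref{eq:LSW} ignores the fact that droplets gain and lose molecules at random. Restoring this effect adds a diffusion term:
\begin{equation}\label{eq:DLSW}
\partial_tc+\partial_x\Big[\Big(\big(\tfrac{x}{L(t)}\big)^{1/3}-1\Big)c\Big]=\partial_x^2[D(x)c],\qquad c(0,t)=0,
\end{equation}
with $L$ as before. This is the forward equation of the following process, in which $u=L^{-1/3}$.

\begin{defin}[Diffusive LSW Process]\label{def:process}
Let $\nu$ be a probability measure on $(0,\infty)$. A diffusive LSW process consists of a continuous function $u:[0,\infty)\ra(0,\infty)$ and a solution of
\begin{equation}\label{eq:SDE}
dX_t=\big(u(t)X_t^{1/3}-1\big)dt+\sqrt{2D(X_t)}\,dW_t,\qquad X_0\sim\nu,
\end{equation}
killed at $\tau=\inf\{t:X_t=0\}$, such that:
\begin{equation}\label{eq:MKV}
u(t)=1\big/\expE[X_t^{1/3}\mid\tau>t],\qquad t\geq0.
\end{equation}
We set $X_t=0$ for $t\geq\tau$.
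\end{defin}

Formal asymptotics for the Becker-D\"oring equations by Vel\'azquez \cite{Vel}, and the studies of diffusive models by Meerson \cite{Meerson} and by Rubinstein and Zaltzman \cite{RZ}, indicate that fluctuations restore universality. Conlon \cite{Conlon10} derived \eqref{eq:DLSW}, with $D$ proportional to $(x_0+x)^{1/3}$, from the Becker-D\"oring equations. He proved well-posedness, and convergence to \eqref{eq:LSW} on bounded time intervals as the diffusion vanishes. To our knowledge the question which motivates the model has remained open:

\begin{prob}[Selection Problem]\label{prob:selection}
Does every solution of \eqref{eq:DLSW} with compactly supported initial data converge, after rescaling, to the smooth self-similar solution of \eqref{eq:LSW}?
\end{prob}

The closest earlier results concern the model of Carr and Penrose \cite{CP}, in which the exponent $1/3$ is replaced by $1$. The drift is then linear, and the unkilled process is Gaussian. Conlon, Dabkowski and Wu \cite{CDW} proved selection for a semiclassical approximation of the diffusive Carr-Penrose model, and Conlon and Dabkowski \cite{CD} proved it for that model itself. With the exponent $1/3$ there is a second obstacle, since the stability of the smooth profile is poorly understood even without diffusion. Niethammer and Vel\'azquez \cite{NV} obtained convergence to it in a perturbative setting. Conlon and Niethammer \cite{CN} obtained global results in a time-averaged sense, and global stability for a model with quadratic drift. Bounds on the coarsening rate for \eqref{eq:LSW} are given in \cite{Conlon11}.

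The drift in \eqref{eq:SDE} depends on the law of the process conditioned on survival. Tough and Nolen \cite{TN} studied equations of this type with bounded drift, together with their Fleming-Viot particle systems, and we take our approach from their work. They first prove estimates which hold for a whole class of drifts, and so require no knowledge of the nonlinearity. These keep mass away from the absorbing boundary and give compactness of the pair formed by the conditional law and the logarithm of the survival probability. They then pass to the limit from arbitrary tight initial data, and conclude that long-time limits of the noisy system are invariant under a deterministic flow. The same scheme led to selection principles for a Fleming-Viot system on the half-line \cite{Tough} and for the $N$-particle branching Brownian motion \cite{BT}. In our setting there is no particle number. The noise vanishes by itself as the droplets grow.

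\subsection*{Summary of results}

Our main result, Theorem \ref{theo:main}, answers Problem \ref{prob:selection} in the affirmative. It covers constant diffusion coefficients as well as Conlon's model. The initial distribution may be any probability measure on $(0,\infty)$ with bounded support.

The proof has three parts. In Theorem \ref{theo:tails} we show that the upper tail of the conditional law is locally exponential, uniformly at large times. This holds for every function $u$ under which the process is eventually killed, and it is the property which the non-smooth self-similar solutions lack. In Theorem \ref{theo:limit} we show that the rescaled conditional laws accumulate on a compact invariant set of solutions of \eqref{eq:LSW}. In \cite{TN} convergence of the limiting flow is a hypothesis. We remove the need for such a hypothesis by proving a rigidity theorem for \eqref{eq:LSW}, Theorem \ref{theo:rigid}, which involves no smallness assumption. These results fit together as follows:
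\[
\begin{tikzcd}[column sep=4cm,row sep=2cm]
\substack{\text{Diffusive LSW process}\\ \text{conditioned on survival}}
\arrow[r,"\text{Theorems \ref{theo:tails} and \ref{theo:limit}}"]
\arrow[rd,swap,"\text{Theorem \ref{theo:main}}"]
&\substack{\text{Solutions of the LSW equation}\\ \text{with locally exponential tails}}
\arrow[d,"\text{Theorem \ref{theo:rigid}}"]\\
&\substack{\text{Smooth self-similar profile}}
\end{tikzcd}
\]
We do not obtain a rate of convergence, and we do not treat the discrete Becker-D\"oring equations.

\section{Statement of Results}

The following is assumed throughout.

\begin{cond}\label{cond:main}
We have $D(x)=\epsilon(x_0+x)^\theta$ with $\epsilon>0$, $x_0>0$ and $0\leq\theta\leq2/3$. The probability measure $\nu$ on $(0,\infty)$ has bounded support.
\end{cond}

\begin{prop}[Existence]\label{prop:exist}
There exists a diffusive LSW process with initial distribution $\nu$.
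\end{prop}

Our results apply to every such process, so we shall not need uniqueness. The smooth profile is the law of the random variable $Z\in(0,1)$ defined by:
\begin{equation}\label{eq:Z}
\Pm(Z>r^3)=(1-r)^{-5/3}\Big(1+\frac r2\Big)^{-4/3}\exp\Big(-\frac{r}{1-r}\Big),\qquad 0\leq r<1.
\end{equation}
We write $\lambda=\expE[Z]/2$ and $\mu_*=\Law(Z/\expE[Z])$.

\begin{theo}[Selection Principle]\label{theo:main}
For every diffusive LSW process we have, as $t\ra\infty$:
\[
\Law\Big(\frac{X_t}{t}\,\Big\vert\,\tau>t\Big)\ra\Law\Big(\frac Z2\Big)\ \text{ weakly},\qquad \frac{L(t)}{t}\ra\frac4{27},\qquad t\,\Pm(\tau>t)\ra\frac{\expE[X_0]}{\lambda}.
\]
\end{theo}

We now state the three theorems from which this follows. The \emph{quantile function} of a probability measure $\mu$ on $(0,\infty)$ is the left-continuous, non-decreasing function
\[
Q(S)=\inf\{x>0:\mu((x,\infty))\leq e^{-S}\},\qquad S>0.
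\]
It is linear when $\mu$ is exponential. We write $\Delta(S)=Q(S+1)-Q(S)$.

\begin{theo}[Locally Exponential Tails]\label{theo:tails}
Let $u\geq0$ be any continuous function, and suppose that the solution of \eqref{eq:SDE} has $\tau<\infty$ almost surely. For every $0<\delta\leq1/4$ there exist $S_\delta,t_\delta\in(0,\infty)$ such that for $t\geq t_\delta$ the quantile function of $\Law(X_t\mid\tau>t)$ satisfies:
\begin{equation}\label{eq:UG}
\lvert Q(S+z)-Q(S)-z\Delta(S)\rvert\leq\delta\Delta(S),\qquad S>S_\delta,\quad 0\leq z\leq1/\delta.
\end{equation}
\end{theo}

Next we describe solutions of \eqref{eq:LSW}, using a clock which runs at the inverse of the mean volume. Measures on $(0,\infty)$ carry the topology of weak convergence.

\begin{defin}[LSW Trajectories]\label{def:traj}
Let $(\mu_\sigma,J_\sigma)_{\sigma\in\Rm}$ be continuous, where each $\mu_\sigma$ is a probability measure on $(0,\infty)$ of mean $1$, and $J$ is non-decreasing with $J_0=0$. Put
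\[
\Lambda_\sigma=e^{J_\sigma},\qquad T(x,\sigma)=e^{-J_\sigma}\mu_\sigma((x/\Lambda_\sigma,\infty)),\qquad u_\sigma=\Lambda_\sigma^{-1/3}\Big/\int x^{1/3}d\mu_\sigma.
\]
We call $(\mu,J)$ an LSW trajectory if $T$ is constant along every positive solution of
\begin{equation}\label{eq:char}
\frac{dx}{d\sigma}=\Lambda_\sigma\big(u_\sigma x^{1/3}-1\big).
\end{equation}
Its shifts are $(\mu_{a+\sigma},J_{a+\sigma}-J_a)_{\sigma\in\Rm}$ for $a\in\Rm$. Convergence of trajectories means locally uniform convergence. We write $Q_\sigma$ for the quantile function of $\mu_\sigma$, and $G_\sigma=Q_\sigma(2)-Q_\sigma(1)$.
\end{defin}

For a diffusive LSW process, \eqref{eq:MKV} says that the drift has mean zero. Hence $\expE[X_t]$ is constant, and
\[
\Lambda(t):=\expE[X_t\mid\tau>t]=\expE[X_0]/\Pm(\tau>t)
\]
is non-decreasing. With $\sigma=\sigma(t)=\int_0^t\Lambda(t')^{-1}dt'$ we define:
\[
\bar\mu_\sigma=\Law(X_t/\Lambda(t)\mid\tau>t),\qquad \bar J_\sigma=-\ln\Pm(\tau>t).
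\]

\begin{theo}[Zero-Noise Limit Theorem]\label{theo:limit}
We have $\sigma(t)\ra\infty$. Every sequence $a_j\ra\infty$ has a subsequence along which $(\bar\mu_{a_j+\sigma},\bar J_{a_j+\sigma}-\bar J_{a_j})_\sigma$ converges to an LSW trajectory. The set $\Omega$ of all such limits is compact and invariant under shifts. On $\Omega$, every $Q_\sigma$ satisfies \eqref{eq:UG} for all $0<\delta\leq1/4$.
\end{theo}

\begin{theo}[Rigidity]\label{theo:rigid}
Let $\Omega$ be a compact, shift-invariant set of LSW trajectories. Suppose that for each $0<\delta\leq1/4$ all their quantile functions satisfy \eqref{eq:UG} with the same constant $S_\delta$.
\begin{enumerate}
\item\label{enum:ancient} A trajectory in $\Omega$ with $\inf_{\sigma\leq0}G_\sigma>0$ is equal to $(\mu_*,\lambda\sigma)_{\sigma\in\Rm}$.
\item\label{enum:alternative} Either $\Omega$ contains $(\mu_*,\lambda\sigma)_{\sigma\in\Rm}$, or every trajectory in $\Omega$ has $\sup_\sigma J_\sigma\leq S_{1/4}$.
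\end{enumerate}
\end{theo}

The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Proof Strategy for Sections \ref{section:estimates}-\ref{section:rigid}}

In Section \ref{section:estimates} we forget \eqref{eq:MKV} and treat $u$ as given. Write the tail of the law as $e^{-H}$. Its departure from an exponential tail is measured by $w=H''/(H')^2$. This quantity appears in the von Mises condition of extreme value theory, and is a close relative of the beta function used by Conlon \cite{Conlon11}. Log-concavity, which is also used in \cite{Conlon11,CDW}, gives $w\geq0$ for the process started at a point. The noise makes the tail Gaussian at time $1$, so that $w$ is small far out. The difficulty is to keep it small for all time, since the concavity of the drift increases $w$.

We control this increase by adding a second term to $w$. Without noise the sum is monotone because the third derivative of the drift is positive. This is the Koebe principle of one-dimensional dynamics \cite{dMvS}. We find a barrier for the sum which also withstands the noise, and which does not depend on $u$. A coupling then takes us from point masses to general initial data. As in \cite{TN}, its success is guaranteed by an event involving only the driving Brownian motions.

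Section \ref{section:limit} carries out the compactness argument of \cite{TN} for the pair $(\bar\mu,\bar J)$.

In Section \ref{section:rigid} we prove that a trajectory which stays away from point masses has a largest droplet $M$. Following \cite{NP}, we measure volumes in units of $M$, so that the velocity field depends on the single parameter $k=(M/L)^{1/3}$. The smooth profile has $k=3/2$. We prove a minimum principle showing that $k\geq3/2$. This makes a certain amplitude at the edge of the support monotone in time, and its limit in the infinite past gives the reverse inequality.

We use the following classical facts.
\begin{itemize}
\item[(F1)] If $F\geq0$ is a Borel log-concave function on $\Rm\times C([0,t])$, then $a\mapsto\expE[F(a,W)]$ is log-concave \cite{Prekopa,Borell}.
\item[(F2)] If $P_s=\frac12P_{zz}+gP_z+f$ on $(-1,1)\times(-1,0]$ with $\lvert g\rvert\leq3$, then $\lvert P_z(0,0)\rvert\leq C(\sup\lvert P\rvert+\sup\lvert f\rvert)$ \cite{Krylov}.
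\item[(F3)] Suppose that $g$ and all its spatial derivatives are continuous. In the interior, bounded weak solutions of $P_s=\frac12P_{zz}+gP_z$ have spatial derivatives of all orders, and each of these is $C^1$ \cite{Krylov}.
\end{itemize}

\section{Estimates for the Process with Prescribed Drift - Theorem \ref{theo:tails}}\label{section:estimates}

In this section $u\geq0$ is an arbitrary continuous function. Let $\psi(x)=\int_0^x(2D)^{-1/2}$ and $Y_t=\psi(X_t)$. By It\^o's formula, $dY_t=b(Y_t,t)dt+dW_t$ until $Y$ hits $0$. To describe $b$, let $\gamma=1-\theta/2$ and $\tilde y=(x_0+x)^\gamma$, which is an increasing affine function of $y=\psi(x)$. Then:
\[
\sqrt{2\epsilon}\,b=u(t)\Big(\tilde y^{\frac{2-3\theta}{2\gamma}}-x_0\tilde y^{-\frac{3\theta}{2\gamma}}\Big)^{1/3}-\tilde y^{-\frac{\theta}{2\gamma}}-\frac{\epsilon\theta}{2}\tilde y^{-1}.
\]
The sign conditions $f'\geq0$, $f''\leq0$, $f'''\geq0$ are preserved by sums and compositions, and the first exponent above lies in $[0,1]$. Writing primes for spatial derivatives, we therefore have on $(0,\infty)$:
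\begin{equation}\label{eq:b}
b'\geq0,\qquad b''\leq0,\qquad b'''\geq0,\qquad -B_0\leq b\leq C(1+y^{1/3}),
\end{equation}
where $B_0$ is a constant and $C$ is locally bounded in time.

For the process started at $Y_0=a$ we define:
\[
T^a(y,t)=\Pm_a(Y_t>y,\ \tau>t),\qquad H^a=-\ln T^a,\qquad p^a=(H^a)',\qquad w^a=(p^a)'/(p^a)^2.
\]
The function $T^a$ solves $T_t=\frac12T''-bT'$ for $y,t>0$, so (F3) applies. The density $-(T^a)'$ is positive by the strong maximum principle. We call $H^a(y,t)-H^a(0,t)$ the \emph{depth} of $y$. Given a bounded, non-decreasing, log-concave function $g\geq0$ which is not identically zero, we write $\pi^{a,t}_g$ for the law of $Y_t$ under the probability measure proportional to $g(Y_t)\Ind(\tau>t)\Pm_a$.

Fix $\oa$ such that $Y_0\leq\oa$ when $X_0\sim\nu$, and let $0<\ua<\oa$. Constants may depend on $\ua$, $\oa$ and $u$. We shall prove the following statements.

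\begin{lem}\label{lem:concave}
The function $H^a(\cdot,t)$ is convex. For $g$ as above and $s<t$, the function $\varphi(y,s)=\expE[g(Y_t);\tau>t\mid Y_s=y]$ is non-decreasing and log-concave in $y$.
\end{lem}

\begin{lem}\label{lem:gauss}
For each $t_*<\infty$ we have $w^a(y,t)\ra0$ as $H^a(y,t)\ra\infty$, uniformly in $a\in[\ua,\oa]$ and $t\in[1,t_*]$.
\end{lem}

\begin{prop}\label{prop:max}
For $0<\delta\leq1/4$ there exists $h_\delta$ with the following property. If $a\in[\ua,\oa]$, $t\geq1$ and $H^a(0,t)\geq h_\delta$, then $w^a(y,t)\leq2\delta$ at every $y$ of depth at least $1+5/\delta$.
\end{prop}

\begin{prop}\label{prop:couple}
There exists $c_0>0$ such that $\lvert\pi^{a,t}_g(A)-\pi^{a',t}_g(A)\rvert\leq1-c_0$ for all $a,a'\in[\ua,\oa]$, all $t\geq1$, all $g$ as above and all Borel sets $A$.
\end{prop}

\begin{prop}\label{prop:tight}
Let $X_0\sim\nu$. There exist scales $\ell(t)>0$ such that the laws $\Law(Y_t/\ell(t)\mid\tau>t)$, $t\geq1$, are tight on the open half-line $(0,\infty)$ and have tails bounded by $Ce^{-cy}$.
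\end{prop}

Lemma \ref{lem:gauss} is proved in the appendix.

\subsection{Proof of Lemma \ref{lem:concave}}

Since $b$ is locally Lipschitz on $(0,\infty)$, we may solve $Y_s=a+\omega_s+\int_0^sb(Y_{s'},s')ds'$ up to the killing time for every continuous path $\omega$, and the comparison principle holds. In particular $Y$ is increasing in $a$. Take two solutions which survive beyond time $t$. As $b$ is concave, a convex combination of them is a subsolution for the same combination of their data $(a,\omega)$. The solution with the combined data therefore lies above it, and survives.

Thus the set of data with $\tau>t$ is convex, and $Y_t$ is concave on it. It follows that $\Ind(Y_t>y,\tau>t)$ is log-concave in $(y,\omega)$, and that $g(Y_t)\Ind(\tau>t)$ is log-concave in $(a,\omega)$. The same holds from any starting time, and we conclude by (F1).\qed

\subsection{Proof of Proposition \ref{prop:max}}

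We drop the superscript $a$. By Lemma \ref{lem:gauss} we may choose $h_\delta$ such that $w(y,1)\leq\delta/4$ whenever $H(y,1)\geq h_\delta$. Let $t_*\geq1$ satisfy $H(0,t_*)\geq h_\delta$, and put $h_1=H(0,t_*)+1$ and $h_2=h_1+4/\delta$.

\medskip\noindent\underline{Step 1}

Since $H(0,\cdot)$ is non-decreasing, the equation $H(y,t)=h$ defines $y(h,t)>0$ for $h\geq h_1$ and $1\leq t\leq t_*$. We use $(h,t)$ as independent variables. Let $m=y_h=1/p$, so that $w=-m_h/m=p_h/p$. The equation $H_t=\frac12(H''-H'^2)-bH'$ becomes $y_t=b+\frac12p(1-w)$. Differentiating twice in $h$ gives:
\begin{align}
(\ln m)_t&=b'+\tfrac12p^2\big[w-w^2-w_h\big],\label{eq:m}\\
w_t&=-b''m+\tfrac12p^2\big[w_{hh}+(4w-1)w_h-2w^2+2w^3\big].\label{eq:w}
\end{align}
Let $y_1,p_1,w_1$ denote values at $h=h_1$. For $h>h_1$ we define:
\[
\rho=\frac{m}{y-y_1},\qquad R=w+2\rho.
\]
Lemma \ref{lem:concave} gives $w_1\geq0$, $p_1\leq p$ and $\rho\leq1/(h-h_1)$. In particular $p(1-w)-p_1(1-w_1)\geq-pw$. Since $1/(y-y_1)=\rho p$, we obtain from \eqref{eq:m} that:
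\[
(\ln\rho)_t\leq b'(y)-\frac{b(y)-b(y_1)}{y-y_1}+\tfrac12p^2\big[w-w^2-w_h+\rho w\big].
\]
The convexity of $b'$ implies
\begin{equation}\label{eq:koebe}
2\rho\Big(b'(y)-\frac{b(y)-b(y_1)}{y-y_1}\Big)\leq\rho\,b''(y)(y-y_1)=b''m,
\end{equation}
which cancels the first term of \eqref{eq:w}. Hence:
\[
R_t\leq\tfrac12p^2\big[w_{hh}+(4w-1-2\rho)w_h-2w^2+2w^3+2\rho w-2\rho w^2+2\rho^2w\big].
\]
As $\rho_h=-\rho(w+\rho)$, we have
\[
w_h=R_h+2\rho(w+\rho),\qquad w_{hh}=R_{hh}+2\rho w_h-2\rho(w+\rho)(w+2\rho).
\]
Substituting these, we arrive at an inequality in which the drift no longer appears:
\begin{equation}\label{eq:R}
R_t\leq\tfrac12p^2\big[R_{hh}+(4w-1)R_h+2w^2(R-1)+\rho^2(4w-4\rho-2)\big].
\end{equation}

\medskip\noindent\underline{Step 2}

Let $\zeta=1/(h-h_2)$. We claim that $R<\delta+\zeta$ on $(h_2,\infty)\times[1,t_*]$. In this region $\rho\leq\delta/4$, so the claim holds at $t=1$. Uniformly in $t$, it holds for large $h$ by Lemma \ref{lem:gauss}, and for $h$ near $h_2$ because $\zeta$ blows up.

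If the claim fails, there is therefore a first time of contact, and a point at which
\[
R=\delta+\zeta,\qquad R_h=-\zeta^2,\qquad R_{hh}\leq2\zeta^3,\qquad R_t\geq0.
\]
There $w=\zeta+d$, where $d=\delta-2\rho\in[\delta/2,\delta]$, and so $2\rho\leq d$. When we substitute into the bracket in \eqref{eq:R} the terms in $\zeta^3$ cancel. The bracket is at most
\[
(2\delta-1)\zeta^2+\big(2d^2+4\rho^2-4(1-\delta)d\big)\zeta+\big(4\rho^2d-2(1-\delta)d^2\big).
\]
All three coefficients are negative, since $4\rho^2\leq d^2$ and $d\leq\delta\leq1/4$. This contradicts $R_t\geq0$ and proves the claim.

At time $t_*$ a point of depth at least $1+5/\delta$ has $\zeta\leq\delta$, so that $w\leq R\leq2\delta$.\qed

\subsection{Proof of Proposition \ref{prop:couple}}

Under the weighted measure, $Y$ is the Doob transform of the original process by the function $\varphi$ of Lemma \ref{lem:concave}. Its transition probabilities do not depend on $a$, and before time $t$ its drift is $b+(\ln\varphi)'$. By that lemma the additional drift is non-negative and non-increasing in $y$.

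Run copies $Y$ and $\hat Y$ of this process from $a<a'$, driven by independent Brownian motions $W$ and $\hat W$ until they meet, and together afterwards. Let $B$ bound both $B_0$ and $b'(\ua/2,s)$ for $s\leq1/2$, and let $s_0=\min(1/2,\ua/(4B))$. Consider the event:
\[
\inf_{s\leq s_0}W_s>-\ua/4,\qquad \int_0^{s_0}e^{-Bs}d(\hat W_s-W_s)<-\oa.
\]
Its probability $c_0$ is positive and does not depend on $a,a',t$ or $g$. On this event $Y$ stays above $\ua/2$ up to time $s_0$. Until the copies meet we then have $d(\hat Y-Y)\leq B(\hat Y-Y)ds+d(\hat W-W)$. Integrating with the factor $e^{-Bs}$ shows that they meet before time $s_0$.\qed

\subsection{Proof of Proposition \ref{prop:tight}}

Let $\tilde\nu$ be the law of $Y_0$, and take $\ua$ small enough that $q=\tilde\nu([\ua,\oa])>0$. Put $T^\nu=\int T^ad\tilde\nu(a)$ and $\underline T=\int_{[\ua,\oa]}T^ad\tilde\nu(a)$. Since $T^a$ is non-decreasing in $a$, we have:
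\begin{equation}\label{eq:trunc}
qT^\nu\leq\underline T\leq T^\nu,\qquad\text{and}\quad q\ra1\text{ as }\ua\ra0.
\end{equation}

Let $\ell_a(t)$ be the point of depth $1$ for $H^a(\cdot,t)$. By convexity, for $K\geq1$:
\begin{equation}\label{eq:twosided}
\Pm_a(Y_t\leq\ell_a/K\mid\tau>t)\leq1/K,\qquad\Pm_a(Y_t>K\ell_a\mid\tau>t)\leq e^{-K}.
\end{equation}
If $\ell_{a'}\geq K^2\ell_a$, then Proposition \ref{prop:couple} with $g=1$ and $A=(0,K\ell_a]$ gives $c_0\leq1/K+e^{-K}$. Hence all the $\ell_a(t)$ with $a\in[\ua,\oa]$ are comparable to $\ell(t):=\ell_{\oa}(t)$, uniformly in $t\geq1$.

The bound on the tails now follows from \eqref{eq:trunc} and \eqref{eq:twosided} with any fixed $\ua$. These also give $\Pm(Y_t\leq y\ell(t)\mid\tau>t)\leq1-q+C(\ua)y$. Letting $y\ra0$ and then $\ua\ra0$, we see that no mass accumulates at the boundary.\qed

\subsection{Proof of Theorem \ref{theo:tails}}

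\noindent\underline{Step 1}

We first compare different starting points. Let $a,a'\in[\ua,\oa]$, $t\geq1$ and $\beta,\delta>0$. Suppose that
\begin{equation}\label{eq:sep}
p^a(\cdot,t)\geq(1+\delta)\beta\quad\text{and}\quad p^{a'}(\cdot,t)\leq(1-\delta)\beta\quad\text{on an interval }[y_-,y_+]\text{ of length }K/\beta.
\end{equation}
We claim that $K$ is bounded in terms of $\delta$ and $c_0$.

Take $g(y)=e^{\beta\min(y,y_+)}\Ind(y\geq y_-)$, and let $\bar y$ be the midpoint of the interval. For $y\in[y_-,y_+]$, integration by parts gives:
\[
\expE_a[g(Y_t);Y_t>y,\tau>t]=(gT^a)(y)+\beta\int_y^{y_+}gT^a,
\]
and likewise for $a'$. On the interval, $gT^a$ decreases and $gT^{a'}$ increases, each at exponential rate at least $\delta\beta$. Therefore:
\[
\pi^{a,t}_g((\bar y,\infty))\leq(1+K)e^{-\delta K/2},\qquad\pi^{a',t}_g((0,\bar y])\leq Ke^{-\delta K/2}.
\]
Proposition \ref{prop:couple} gives $(1+2K)e^{-\delta K/2}\geq c_0$, which proves the claim.

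\medskip\noindent\underline{Step 2}

Let $t_j\ra\infty$ and $S_j\ra\infty$. It suffices to show that the quantile function at time $t_j$ satisfies
\begin{equation}\label{eq:seq}
\big(Q(S_j+z)-Q(S_j)\big)/\Delta(S_j)\ra z\quad\text{locally uniformly in }z\geq0.
\end{equation}
The law of $Y_1$ has a positive density and $\tau<\infty$ almost surely. So killing is certain from almost every position at time $1$, and hence from $Y_0=\oa$. Thus $H^a(0,t)\ra\infty$ uniformly in $a\leq\oa$.

Define $y_j$ by $T^\nu(y_j,t_j)=e^{-S_j}T^\nu(0,t_j)$, and fix $\ua$. By \eqref{eq:trunc} we have $\underline T(y_j,t_j)/\underline T(0,t_j)\ra0$. Hence there exist $a_j\in[\ua,\oa]$ for which the depth of $y_j$ tends to infinity. Put $m_j=1/p^{a_j}(y_j,t_j)$. Convexity gives $m_j/y_j\ra0$. Since $w$ is the derivative of $\ln p$ with respect to depth, Proposition \ref{prop:max} gives:
\[
m_jp^{a_j}(y_j+m_jz,t_j)\ra1\quad\text{locally uniformly in }z\in\Rm.
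\]

The same holds with $a$ in place of $a_j$, uniformly in $a\in[\ua,\oa]$. Indeed $p^a$ is non-decreasing. A fixed excess over $1$ at some $z$ would persist to the right of $z$, and a fixed deficit would persist to the left. Either would produce \eqref{eq:sep}, in one order or the other, with $\delta$ fixed and $K$ arbitrarily large.

Integrating in $z$ and averaging over $a$, we find that $\underline T(y_j+m_jz,t_j)/\underline T(y_j,t_j)\ra e^{-z}$ locally uniformly. By \eqref{eq:trunc} and a diagonal argument as $\ua\ra0$, the same is true of $T^\nu$ for some sequence $m_j=o(y_j)$. Inverting this relation gives \eqref{eq:seq} for the quantiles of $Y_{t_j}$. Finally, the derivative of $\psi^{-1}$ is a multiple of a power of $y+C$. It is asymptotically constant on intervals of length $o(y_j)$ around $y_j$, so \eqref{eq:seq} holds for $X_{t_j}$.\qed

\section{Zero-Noise Limit Theorem}\label{section:limit}

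We now impose \eqref{eq:MKV}. Before proving Theorem \ref{theo:limit} we show that the system does coarsen.

\begin{lem}\label{lem:coarsen}
We have $\limsup_{t\ra\infty}\Lambda(t)/t>0$. In particular $\Lambda(t)\ra\infty$ and $\tau<\infty$ almost surely.
\end{lem}

\subsection{Proof of Lemma \ref{lem:coarsen}}

Suppose that $\Lambda(t)=o(t)$. By Jensen's inequality $u(t)\geq\Lambda(t)^{-1/3}\geq3t^{-1/3}$ for $t\geq t_0$, where $t_0$ is large. Let $\xi_t=X_t/t$ and $F(\xi)=(2-\xi)_+^3$. When $1\leq\xi_t\leq2$ the drift of $X$ is at least $2$, so that of $\xi$ is non-negative. By It\^o's formula the drift of $F(\xi_t)$ is at most $Ct^{\theta-2}$ as long as $\xi_t\geq1$.

Given $\xi_{t_0}\geq2$, which has positive probability, the probability that $\xi$ ever reaches $1$ is therefore at most $Ct_0^{\theta-1}<1$. Hence $\expE[X_t]\geq ct$ for $t\geq t_0$. This is impossible because $\expE[X_t]$ is constant.\qed

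\subsection{Proof of Theorem \ref{theo:limit}}

\noindent\underline{Step 1}

We have $\psi^{-1}(y)\sim cy^{1/\gamma}$ as $y\ra\infty$. Proposition \ref{prop:tight} and Lemma \ref{lem:coarsen} therefore show that $\ell(t)\ra\infty$ and that $\Lambda(t)$ is comparable to $\ell(t)^{1/\gamma}$. At large times the measures $\bar\mu_\sigma$ are thus tight on $(0,\infty)$, with bounded second moments. In particular $u(t)\leq C\Lambda(t)^{-1/3}$, and all limit points have mean $1$.

\medskip\noindent\underline{Step 2}

Fix a large $t$ and condition on $\tau>t$. Until it is killed, $\hat X_s=X_{t+s\Lambda(t)}/\Lambda(t)$ satisfies:
\begin{equation}\label{eq:rescaled}
\hat X_s=\hat X_0+\int_0^s\big(\hat u(s')\hat X_{s'}^{1/3}-1\big)ds'+N_s,\qquad\hat u(s)=\Lambda(t)^{1/3}u(t+s\Lambda(t))\leq C.
\end{equation}
Here $N$ is a martingale. Since $\expE[\hat X_s]=1$, we have $\expE[\sup_{s'\leq s}N_{s'}^2]\leq Cs\Lambda(t)^{\theta-1}$, which tends to $0$ as $t\ra\infty$.

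Killing by time $s$ requires $\hat X_0\leq s+\sup_{s'\leq s}\lvert N_{s'}\rvert$. By Step 1 its probability tends to $0$ when we let $t\ra\infty$ and then $s\ra0$. In the same limit $\Lambda(t+s\Lambda(t))/\Lambda(t)\ra1$, and $\sup_{s'\leq s}\lvert\hat X_{s'}-\hat X_0\rvert\ra0$ in probability.

For small $s$ and large $t$, the clock $\sigma$ therefore advances by at least $s/2$ during $[t,t+s\Lambda(t)]$. It follows that $\sigma(t)\ra\infty$, and that the shifts of $(\bar\mu,\bar J)$ are asymptotically equicontinuous. The Arzel\`a-Ascoli theorem gives subsequential limits and the compactness of $\Omega$. Invariance under shifts is immediate from the definition of $\Omega$.

\medskip\noindent\underline{Step 3}

Consider a sequence converging to $(\mu,J)$. By shift invariance it is enough to check Definition \ref{def:traj} between times $0$ and $\sigma>0$. We use \eqref{eq:rescaled} with $\sigma(t)=a_j$. The function $\hat u$ converges locally uniformly, and the limiting equation is \eqref{eq:char} under the time change $ds=\Lambda_\sigma d\sigma$.

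Let $\Psi(x)$ be the position at time $\sigma$ of the solution of \eqref{eq:char} started from $x$, frozen if it reaches $0$. If $\hat X_0\ra x>0$ and $N\ra0$ uniformly, then $\hat X$ converges at the corresponding time to $\Psi(x)$. This follows from Gronwall's inequality away from $0$, and from the fact that the drift is at most $-1/2$ near $0$. Hence for $f\in C_c((0,\infty))$, extended by $f(0)=0$:
\[
e^{-J_\sigma}\int f(\Lambda_\sigma x)\,d\mu_\sigma(x)=\int f(\Psi(x))\,d\mu_0(x).
\]
So $(\mu,J)$ is an LSW trajectory.

Theorem \ref{theo:tails} applies by Lemma \ref{lem:coarsen}, and \eqref{eq:UG} is unaffected by scaling. Quantile functions converge at the continuity points of their limit. Thus $Q_\sigma$ satisfies \eqref{eq:UG} when $S$, $S+1$ and $S+z$ are continuity points, and in general by left-continuity.\qed

\section{Rigidity of LSW Trajectories - Theorem \ref{theo:rigid}}\label{section:rigid}

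Throughout this section $\Omega$ is as in Theorem \ref{theo:rigid}. Compactness and Jensen's inequality give:
\begin{equation}\label{eq:basic}
1\leq u_\sigma\Lambda_\sigma^{1/3}\leq C,\qquad J_{\sigma+1}-J_\sigma\leq C.
\end{equation}
For $\sigma'<\sigma$, the flow of \eqref{eq:char} is an increasing homeomorphism from some interval $(x_\dagger,\infty)$ onto $(0,\infty)$, and $T(x_\dagger,\sigma')=e^{-J_\sigma}$. It carries quantiles to quantiles. Therefore
\[
x(h,\sigma):=\Lambda_\sigma Q_\sigma(h-J_\sigma)
\]
solves \eqref{eq:char} for as long as $h>J_\sigma$. We call $h$ the \emph{label} of this solution and $h-J_\sigma$ its depth.

Markov's inequality gives $Q_\sigma(S)\leq e^S$, so that $x(h,\sigma)\leq e^h$. Together with \eqref{eq:basic}, it shows that labels $h>h'>J_\sigma$ at distinct positions satisfy:
\begin{equation}\label{eq:stretch}
\frac{d}{d\sigma}\ln\big(x(h,\sigma)-x(h',\sigma)\big)\geq\frac13e^{-2(h-J_\sigma)/3}.
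\end{equation}

We call a trajectory \emph{degenerate} if $x(h,\sigma)$ is constant in $h$ for large $h$. This does not depend on $\sigma$. Taking $z=2$ in \eqref{eq:UG} gives $\lvert\Delta(S+1)-\Delta(S)\rvert\leq\Delta(S)/4$ for $S>S_{1/4}$. So on a degenerate trajectory every $Q_\sigma$ is constant on $(S_{1/4},\infty)$, while on a non-degenerate one $\Delta(S)>0$ for all $S>S_{1/4}$.

Let $\calS$ be the set of non-decreasing $C^1$ functions $f:(0,\infty)\ra[0,\infty)$ such that:
\[
f'(S)\text{ is non-increasing}\qquad\text{and}\qquad S^2f'(S)\text{ is non-decreasing}.
\]
This set is closed under finite pointwise limits, since the two monotonicity properties pass to the limit and force the derivative to be continuous. A non-constant $f\in\calS$ has $f'>0$, and:
\begin{equation}\label{eq:ratio}
1\leq f'(S)/f'(S')\leq(S'/S)^2,\qquad 0<S<S'.
\end{equation}

Theorem \ref{theo:rigid} will follow from the next three statements.

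\begin{lem}\label{lem:shape}
Suppose that a non-degenerate trajectory in $\Omega$ has $J_\sigma-J_{\sigma'}>S_\delta$. Then there is a non-constant $f\in\calS$ with $f(S-2\delta)\leq Q_\sigma(S)\leq f(S+2\delta)$ for $2\delta<S\leq1/\delta$.
\end{lem}

\begin{lem}\label{lem:spread}
Trajectories in $\Omega$ have the following properties.
\begin{enumerate}
\item\label{enum:rate} If $G_\sigma\geq\eta>0$ then $J_{\sigma+a_\eta}\geq J_\sigma+1$, where $a_\eta$ depends only on $\eta$.
\item\label{enum:future} A non-degenerate trajectory has $J_\sigma\ra\infty$ and $\liminf G_\sigma>0$ as $\sigma\ra\infty$.
\item\label{enum:past} If $\inf_{\sigma\leq0}G_\sigma>0$, then $Q_\sigma\in\calS$ for every $\sigma$, and $\inf_{\sigma\in\Rm}G_\sigma>0$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:liouville}
A trajectory in $\Omega$ with $\inf_{\sigma\in\Rm}G_\sigma>0$ is equal to $(\mu_*,\lambda\sigma)_{\sigma\in\Rm}$.
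\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:rigid}]
Part \ref{enum:ancient} follows from Part \ref{enum:past} of Lemma \ref{lem:spread} and Proposition \ref{prop:liouville}.

Suppose that $\Omega$ contains a non-degenerate trajectory, and take a limit of its shifts as $a\ra\infty$. By Lemma \ref{lem:shape} and Part \ref{enum:future} of Lemma \ref{lem:spread}, the limit has continuous quantile functions and $\inf_\sigma G_\sigma>0$. It equals $(\mu_*,\lambda\sigma)_\sigma$ by Proposition \ref{prop:liouville}.

On a degenerate trajectory, all labels $h>S_{1/4}$ lie at the top of the support at time $0$. There $u_\sigma x^{1/3}\geq1$, so these labels never reach $0$. Hence $J_\sigma\leq S_{1/4}$ for all $\sigma$. This proves Part \ref{enum:alternative}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:shape}}

Let $\Psi:(x_\dagger,\infty)\ra(0,\infty)$ be the flow from $\sigma'$ to $\sigma$. The right hand side $v$ of \eqref{eq:char} has $v''\leq0$ and $v'''\geq0$. Fix $x>x_1>x_\dagger$, and consider
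\[
w=-\Psi''(x)/\Psi'(x),\qquad\rho=\Psi'(x)/(\Psi(x)-\Psi(x_1))
\]
as functions of the final time. The derivative of $w$ is $-v''\Psi'\geq0$, and the calculation \eqref{eq:koebe} shows that $w+2\rho$ is non-increasing. Initially $w=0$ and $\rho=1/(x-x_1)$. Letting $x_1\downarrow x_\dagger$ we obtain $0\leq-\Psi''/\Psi'\leq2/(x-x_\dagger)$.

Put $d=x(J_\sigma+1,\sigma')-x(J_\sigma,\sigma')>0$. We have just shown that $f(S)=\Psi(x_\dagger+Sd)/\Lambda_\sigma$ belongs to $\calS$. The point $x_\dagger$ lies between $x(J_\sigma,\sigma')$ and $x(J_\sigma+z,\sigma')$ for every $z>0$. So \eqref{eq:UG} gives first $0\leq x_\dagger-x(J_\sigma,\sigma')\leq\delta d$, and then:
\[
\lvert x(J_\sigma+S,\sigma')-x_\dagger-Sd\rvert\leq2\delta d,\qquad0<S\leq1/\delta.
\]
Since $Q_\sigma(S)=\Psi(x(J_\sigma+S,\sigma'))/\Lambda_\sigma$, we are done.\qed

\subsection{Proof of Lemma \ref{lem:spread}}

For Part \ref{enum:rate} we may take $\sigma=0$. As long as $J<1$, the distance between labels $1$ and $2$ grows at a fixed exponential rate by \eqref{eq:stretch}. It starts from at least $\eta$ and cannot exceed $e^2$. This bounds the time which $J$ takes to reach $1$.

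We turn to Part \ref{enum:future}. If $J$ were bounded above, the same argument applied to two labels above $\sup J$ at distinct positions would give a contradiction. So $J_\sigma\ra\infty$, and Lemma \ref{lem:shape} applies with $\delta\ra0$ as $\sigma\ra\infty$. In particular $G_\sigma>0$ for large $\sigma$.

Let $0\leq a\leq1$ and $d=J_{\sigma+a}-J_\sigma$, which is bounded. The labels of depths $1$ and $2$ at time $\sigma+a$ had depths $1+d$ and $2+d$ at time $\sigma$. Lemma \ref{lem:shape}, \eqref{eq:ratio} and \eqref{eq:stretch} therefore give, as $\sigma\ra\infty$:
\begin{equation}\label{eq:G}
\frac{G_{\sigma+a}}{G_\sigma}\geq e^{-d}\Big(\frac1{(1+d)^2}-o(1)\Big)\exp\Big(\frac a3e^{-2(2+d)/3}\Big)\geq c.
\end{equation}
Suppose that $G_{\sigma_j}\ra0$ along some $\sigma_j\ra\infty$. Lemma \ref{lem:shape} and \eqref{eq:ratio} give $Q_{\sigma_j}(S)-Q_{\sigma_j}(1)\ra0$ for every $S$. Any limit of the shifts by $\sigma_j$ thus has a point mass at time $0$. A point mass does not move under \eqref{eq:char}, so $J_{\sigma_j+1}-J_{\sigma_j}\ra0$. Then \eqref{eq:G} gives $G_{\sigma_j+1}\geq G_{\sigma_j}$ for large $j$.

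Consequently there exists $\eta_0>0$ such that, for all large $\sigma$, $G_\sigma\leq\eta_0$ implies $G_{\sigma+1}\geq G_\sigma$. Together with the lower bound $c$ in \eqref{eq:G}, this proves Part \ref{enum:future}.

Under the hypothesis of Part \ref{enum:past}, Part \ref{enum:rate} gives $J_\sigma\ra-\infty$ as $\sigma\ra-\infty$. If the trajectory were degenerate, labels $1$ and $2$ would share a position at very negative times, and hence at time $0$. So it is non-degenerate. Lemma \ref{lem:shape} then applies at every time with every $\delta$, which gives $Q_\sigma\in\calS$. It follows that $G$ is continuous and positive, and we conclude using Part \ref{enum:future}.\qed

\subsection{Proof of Proposition \ref{prop:liouville}}

Let $\calA$ be the set of trajectories in $\Omega$ with $G_\sigma\geq\eta$ for all $\sigma$, where $\eta>0$ is such that $\calA$ contains the given one. By Lemma \ref{lem:spread} their quantile functions lie in $\calS$, so that $\calA$ is compact and invariant under shifts. All constants below are uniform over $\calA$. By \eqref{eq:basic} and Lemma \ref{lem:spread}:
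\begin{equation}\label{eq:linear}
ca-C\leq J_\sigma-J_{\sigma-a}\leq C(1+a),\qquad a\geq0.
\end{equation}
Concavity gives $\eta\leq Q_\sigma'(1)\leq Q_\sigma(1)\leq e$. Using \eqref{eq:ratio} we deduce:
\begin{equation}\label{eq:Qbounds}
Q_\sigma(S)\leq e(1\vee S),\qquad Q'_\sigma(S)\geq\frac{\eta}{(1\vee S)^2},\qquad Q_\sigma(\infty)-Q_\sigma(S)\geq SQ_\sigma'(S).
\end{equation}

\medskip\noindent\underline{Step 1}

We show that there is a largest droplet. Fix a label $h$ and let $\xi_h(\sigma)=x(h,\sigma)/\Lambda_\sigma$. By \eqref{eq:char} and \eqref{eq:basic}, the derivative of $x^{2/3}$ is at most $C\Lambda_\sigma^{2/3}$. Since $\Lambda_{\sigma-a_\eta}\leq\Lambda_\sigma/e$, we have:
\[
\xi_h(\sigma-a_\eta)^{2/3}\geq e^{2/3}\big(\xi_h(\sigma)^{2/3}-Ca_\eta\big).
\]
If $\xi_h$ ever exceeded a large constant, it would therefore grow exponentially backwards in time. By \eqref{eq:linear} and \eqref{eq:Qbounds} it grows at most linearly. Hence $1\leq Q_\sigma(\infty)\leq C$. The function $M_\sigma=\Lambda_\sigma Q_\sigma(\infty)$ solves \eqref{eq:char}, being a limit of solutions.

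\medskip\noindent\underline{Step 2}

We claim that:
\begin{equation}\label{eq:edge}
Q_\sigma(\infty)-Q_\sigma(S)\leq C(1+S)^{-c}.
\end{equation}
It is enough to prove this at time $0$. For $S\geq2$ and $\sigma\leq0$ let $\chi(\sigma)=(\xi_{2S}-\xi_S)/(\xi_S-\xi_1)$. Concavity of $Q_\sigma$ gives $\chi\leq2$. The cube root is uniformly concave on bounded intervals, so by Step 1:
\[
-\frac{d}{d\sigma}\ln\chi=u_\sigma\Lambda_\sigma^{1/3}\Bigg(\frac{\xi_S^{1/3}-\xi_1^{1/3}}{\xi_S-\xi_1}-\frac{\xi_{2S}^{1/3}-\xi_S^{1/3}}{\xi_{2S}-\xi_S}\Bigg)\geq c(\xi_S-\xi_1).
\]
The depth $d$ of label $1$ lies in $[1,C(1+\lvert\sigma\rvert)]$. For $-S\leq\sigma\leq0$, \eqref{eq:Qbounds} thus gives:
\[
\xi_S-\xi_1\geq\eta\Big(\frac1d-\frac1{d+S-1}\Big)\geq\frac{c}{1+\lvert\sigma\rvert}.
\]
Integrating over $[-S,0]$ we find $\chi(0)\leq2S^{-c}$, so that $Q_0(2S)-Q_0(S)\leq CS^{-c}$. Summing over $S,2S,4S,\ldots$ proves \eqref{eq:edge}.

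In particular $k=u_\sigma M_\sigma^{1/3}\in[1,C]$ depends continuously on the time and on the trajectory in $\calA$.

\medskip\noindent\underline{Step 3}

We change variables to $z=r^3=x/M_\sigma$ and $ds=(\Lambda_\sigma/M_\sigma)d\sigma$, with $s=0$ at $\sigma=0$. By Step 1 the two clocks run at comparable rates. Equation \eqref{eq:char} becomes $dz/ds=-V_{k(s)}(z)$, where:
\[
V_k(z)=1-kr+(k-1)r^3=(1-r)\big(1-(k-1)(r+r^2)\big).
\]
For $0\leq z<1$ let $H(z,s)=-\ln T(zM_\sigma,\sigma)$. The definition of $u_\sigma$ reads:
\begin{equation}\label{eq:k}
\frac1{k(s)}=\int_0^1e^{H(0,s)-H(r^3,s)}dr.
\end{equation}

The function $H$ is $C^1$ on $[0,1)\times\Rm$. To see this, go back to a time at which $J$ is strictly smaller. At that time $-\ln T$ is $C^1$, with positive derivative, on an open interval containing the backward image of $[0,M_\sigma)$. The backward flow is $C^1$ up to $x=0$, because solutions reach $0$ with non-zero speed, which makes $x^{-2/3}$ uniformly integrable along them. Using \eqref{eq:Qbounds}, we have:
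\begin{equation}\label{eq:H}
H_s=V_kH_z,\qquad0<H_z(z,s)\leq C\big(1+H(z,s)-H(0,s)\big)^2.
\end{equation}

Fix $\kappa\in[1,3/2]$, so that $V_\kappa>0$ on $[0,1)$, and put $\Gamma_\kappa=V_\kappa H_z$. Write $z_h(s)$ for the position of label $h$. Along $z_h$ the derivative of $\ln H_z$ is $V_k'$. A direct calculation then gives:
\begin{equation}\label{eq:Gamma}
\frac{d}{ds}\ln\Gamma_\kappa(z_h(s),s)=\frac{V_k'V_\kappa-V_\kappa'V_k}{V_\kappa}=-(k-\kappa)\Phi_\kappa(z_h),\qquad\Phi_\kappa=\frac{(1-r)^2(1+2r)}{3r^2V_\kappa}.
\end{equation}
The crucial point is that $\Phi_\kappa$ is decreasing. Indeed $V_{3/2}=\frac12(1-r)^2(2+r)$, so that
\[
\Phi_{3/2}=\frac{2(1+2r)}{3r^2(2+r)},\qquad\Phi_\kappa=\Phi_{3/2}\cdot\frac{1-\frac12(r+r^2)}{1-(\kappa-1)(r+r^2)}.
\]
The first function decreases to $2/3$ as $r\uparrow1$, and the last factor is positive and non-increasing.

Fix labels $h>h'$. As $s\ra-\infty$ their depths tend to infinity. By \eqref{eq:ratio} the ratio of their values of $H_z$ tends to $1$. By \eqref{eq:edge} both positions tend to $1$, and by the last bound in \eqref{eq:Qbounds} we have $(1-z_h)/(1-z_{h'})\ra1$. Since $V_\kappa$ has a zero of order one or two at $z=1$, the ratio of their values of $V_\kappa$ also tends to $1$. Integrating \eqref{eq:Gamma}, we obtain:
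\begin{equation}\label{eq:key}
\ln\frac{\Gamma_\kappa(z_h(s),s)}{\Gamma_\kappa(z_{h'}(s),s)}=\int_{-\infty}^s(k-\kappa)\big[\Phi_\kappa(z_{h'})-\Phi_\kappa(z_h)\big]ds'.
\end{equation}

\medskip\noindent\underline{Step 4}

We show that $k\geq3/2$. By compactness and shift invariance, the infimum $\kappa$ of $k$ over all times and all of $\calA$ is attained by some trajectory at $s=0$. Suppose that $\kappa<3/2$.

By \eqref{eq:key}, $\Gamma_\kappa(\cdot,0)$ is non-decreasing. It is not constant. Indeed $V_\kappa\geq c(1-z)$, while $(1-z)H_z$ is at least the depth of $z$ by \eqref{eq:Qbounds}. The bound \eqref{eq:H} allows us to differentiate \eqref{eq:k} under the integral sign. As $k(0)=\kappa$, we get:
\[
\frac{d}{ds}\frac1k\Big\vert_{s=0}=\int_0^1\big(\Gamma_\kappa(0,0)-\Gamma_\kappa(r^3,0)\big)e^{H(0,0)-H(r^3,0)}dr<0.
\]
This is impossible at a minimum of $k$.

\medskip\noindent\underline{Step 5}

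We now take any trajectory in $\calA$, set $\kappa=3/2$ and drop the subscript $\kappa$. Let $\beta=k-3/2\geq0$. We show that $\beta$ is integrable.

At depth $1$, the bounds on $Q_\sigma$ show that $z$, $1-z$ and $\Gamma$ are bounded above and below by positive constants. Follow the label of depth $1$ at time $s$ back to time $s-a$. There $\Gamma\leq C(1+a)^2$ by \eqref{eq:linear} and \eqref{eq:H}. Since $\Phi\geq2/3$, \eqref{eq:Gamma} gives:
\begin{equation}\label{eq:log}
\int_{s-a}^s\beta\,ds'\leq C\ln(2+a).
\end{equation}

By \eqref{eq:key}, $\Gamma(z,s)$ increases to a limit $\alpha(s)\in(0,\infty]$ as $z\uparrow1$. Fix $z\in(0,1)$, and let $h'$ be the label at $z$ at time $s$. Since $V_k>0$ near $0$ uniformly, the earlier positions of this label are bounded below in terms of $z$. By \eqref{eq:linear} and \eqref{eq:edge} we also have $1-z_{h'}(s-a)\leq C(1+a)^{-c}$. Letting $h\ra\infty$ in \eqref{eq:key}, we find:
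\begin{equation}\label{eq:alpha}
0\leq\ln\frac{\alpha(s)}{\Gamma(z,s)}=\int_{-\infty}^s\beta\,\big[\Phi(z_{h'})-\tfrac23\big]ds'\leq C_z\int_0^\infty\frac{\beta(s-a)}{(1+a)^c}\,da,
\end{equation}
where $C_z$ is bounded when $z$ is bounded away from $0$. Splitting the last integral into dyadic intervals and using \eqref{eq:log}, we see that it is bounded uniformly in $s$. Taking $z$ of depth $1$, we conclude that $c\leq\alpha(s)\leq C$.

Integrating \eqref{eq:Gamma} and letting $h\ra\infty$ gives:
\[
\ln\alpha(s_2)-\ln\alpha(s_1)=-\frac23\int_{s_1}^{s_2}\beta\,ds.
\]
Hence $\int_\Rm\beta\,ds<\infty$, and $\alpha$ is non-increasing with a finite limit $\alpha_-$ at $-\infty$.

\medskip\noindent\underline{Step 6}

We now have $\Gamma\leq\alpha_-$ everywhere. As $\beta$ is integrable, \eqref{eq:alpha} shows that $\Gamma(z,s)\ra\alpha_-$ as $s\ra-\infty$ for every $z\in(0,1)$. Define:
\[
\Theta(z)=\int_0^z\frac{dz'}{V_{3/2}(z')}=\frac{2r}{1-r}+\frac{10}3\ln(1-r)+\frac83\ln\Big(1+\frac r2\Big),\qquad I(\alpha)=\int_0^1e^{-\alpha\Theta(r^3)}dr.
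\]
By dominated convergence $H(z,s)-H(0,s)\ra\alpha_-\Theta(z)$, and so $1/k(s)\ra I(\alpha_-)$ by \eqref{eq:k}. Since $\beta$ is integrable, this limit is $2/3$.

The function $I$ is strictly decreasing. Moreover
\[
\frac{d}{dz}\big(V_{3/2}\,e^{-\Theta/2}\big)=-\frac32\frac{dr}{dz}e^{-\Theta/2},
\]
and integrating over $(0,1)$ gives $I(1/2)=2/3$. Therefore $\alpha_-=1/2$. It follows that $H(z,s)-H(0,s)\leq\Theta(z)/2$ at all times. By \eqref{eq:k} and Step 4:
\[
\frac23\geq\frac1{k(s)}\geq I(1/2)=\frac23.
\]
Equality forces $k\equiv3/2$ and $H(z,s)-H(0,s)=\Theta(z)/2$.

Since $e^{-\Theta/2}$ is the tail \eqref{eq:Z}, we have $\mu_\sigma=\mu_*$ and $\Lambda_\sigma=\expE[Z]M_\sigma$. Finally $dM_\sigma/d\sigma=(k-1)\Lambda_\sigma=\lambda M_\sigma$, so that $J_\sigma=\lambda\sigma$.\qed

\section{Selection of the Smooth Profile - Theorem \ref{theo:main}}

Let $\Omega$ be the limit set of Theorem \ref{theo:limit}, to which Theorem \ref{theo:rigid} applies. We write $t(\sigma)$ for the inverse of $\sigma(t)$. By the definition of the clock:
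\begin{equation}\label{eq:clock}
\frac{t(\sigma)}{\Lambda(t(\sigma))}=\int_0^\sigma e^{-(\bar J_\sigma-\bar J_{\sigma-a})}da.
\end{equation}

\medskip\noindent\underline{Step 1}

Suppose that every trajectory in $\Omega$ has $\sup J\leq S_{1/4}$. For each $K$ we then have $\bar J_\sigma-\bar J_{\sigma-K}\leq S_{1/4}+1$ for all large $\sigma$. By \eqref{eq:clock} this gives $t/\Lambda(t)\ra\infty$, contradicting Lemma \ref{lem:coarsen}. Part \ref{enum:alternative} of Theorem \ref{theo:rigid} therefore shows that $(\mu_*,\lambda\sigma)_\sigma\in\Omega$.

\medskip\noindent\underline{Step 2}

Fix a metric for weak convergence. The quantile function of $\mu_*$ is continuous and strictly increasing. So for all small $\delta>0$, $Q(2)-Q(1)$ is bounded below by a positive constant on the closed ball of radius $\delta$ around $\mu_*$. By Step 1 there exist $a_j\ra\infty$ such that $\bar\mu_\sigma$ is within $\delta/2$ of $\mu_*$ for $a_j-j\leq\sigma\leq a_j$.

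Suppose that $\bar\mu_\sigma$ lies outside the ball at arbitrarily large times, and let $a_j'$ be its first exit time after $a_j$. A limit of the shifts by $a'_j$ stays in the ball for all $\sigma\leq0$, and is at distance $\delta$ from $\mu_*$ at $\sigma=0$. This contradicts Part \ref{enum:ancient} of Theorem \ref{theo:rigid}. Hence $\bar\mu_\sigma\ra\mu_*$. Applying Part \ref{enum:ancient} once more, we see that $(\mu_*,\lambda\sigma)_\sigma$ is the only element of $\Omega$.

\medskip\noindent\underline{Step 3}

We now know that $\bar J_\sigma-\bar J_{\sigma-a}\ra\lambda a$ for every $a$. In particular $\bar J_\sigma-\bar J_{\sigma-a}\geq\lambda a/2-C$ for $0\leq a\leq\sigma$. Dominated convergence in \eqref{eq:clock} gives $\Lambda(t)/t\ra\lambda$, which is the last assertion of the theorem. The conditional law of $X_t/t$ then converges to that of $\lambda Z/\expE[Z]=Z/2$. The conditional means are bounded, so the moments of order $1/3$ also converge. Since $\expE[Z^{1/3}]=I(1/2)=2/3$, we conclude that:
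\[
\frac{L(t)}t=\expE\big[(X_t/t)^{1/3}\mid\tau>t\big]^3\ra\frac12\Big(\frac23\Big)^3=\frac4{27}.
\]
\qed

\section{Appendix}

It remains to prove two statements which concern bounded time intervals. We use the notation of Section \ref{section:estimates}.

\subsection{Proof of Lemma \ref{lem:gauss}}

All limits are taken as $y\ra\infty$, uniformly in $a\in[\ua,\oa]$ and $t\in[1/2,t_*]$. By \eqref{eq:b}, $Y$ can reach $y$ by time $t$ only if $\sup_{s\leq t}W_s\geq y-C(1+y^{1/3})$. On the other hand $Y_s\geq a+W_s-B_0s$ for as long as the right hand side is positive. The reflection principle therefore gives:
\[
H^a(y,t)=(1+o(1))\frac{y^2}{2t}.
\]
In particular $H^a\ra\infty$ is equivalent to $y\ra\infty$. By convexity, $p^a(y,t)=(1+o(1))y/t$.

For $t\geq1$ let $p_0=p^a(y,t)$, and define $P(z,s)=p^a(y+z/p_0,t+s/p_0^2)/p_0$ for $\lvert z\rvert<1$ and $-1<s\leq0$. Then $P\ra1$ uniformly, and:
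\[
P_s=\tfrac12P_{zz}-(P+b/p_0)P_z-b'P/p_0^2.
\]
Both $b/p_0$ and $b'/p_0^2$ tend to $0$ by \eqref{eq:b}. Applying (F2) to $P-1$ gives $w^a(y,t)=P_z(0,0)\ra0$.\qed

\subsection{Proof of Proposition \ref{prop:exist}}

For continuous $u\geq0$, let $X^u$ solve \eqref{eq:SDE}, and let $\mathcal Fu(t)$ be the right hand side of \eqref{eq:MKV}. By comparison $X^u\geq X^0$. Hence $0<\mathcal Fu(t)\leq K(t):=1/\expE[(X^0_t)^{1/3}]$, and $K$ is continuous.

Consider the closed convex set $\{u\in C([0,\infty)):0\leq u\leq K\}$, with the topology of locally uniform convergence. By Girsanov's theorem, the law of $Y$ stopped at $\tau\wedge t$ has a density with respect to that of stopped Brownian motion. The drift in \eqref{eq:b} is sublinear, so on our set this density is bounded in every $L^q$ with $q<\infty$, and depends continuously on $u$ in $L^2$. By the Cauchy-Schwarz inequality, $\mathcal F$ is continuous and its image is equicontinuous on bounded intervals. The Schauder-Tychonoff theorem provides a fixed point.\qed

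\end{document}
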